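\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\ad}{\mathrm{ad}}
\newcommand{\eps}{\varepsilon}\newcommand{\bs}{\backslash}
\newcommand{\bv}{\mathbf v}\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\hgt}{ht}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{Mass equidistribution for half-integral weight forms of arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be a holomorphic cuspidal Hecke eigenform of weight $k+\frac12$, of any level and character, whose Waldspurger lift has conductor $q$. Under the Generalized Riemann Hypothesis (GRH), we show that the mass of $g$, pushed forward to a fixed modular curve, equidistributes at the rate $(\log 2kq)^{-1/4+\eps}$. This gives the half-integral weight analogue of the conjecture of Kowalski, Michel and VanderKam. For fixed weight the densities converge locally uniformly. As an application, we evaluate under GRH a first moment of quadratic twists over discriminants smaller than the level.
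\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The Quantum Unique Ergodicity conjecture of Rudnick and Sarnak \cite{RS} predicts that high energy eigenfunctions on a negatively curved manifold spread out evenly. On the modular surface it is known for Hecke--Maass cusp forms \cite{Li,So2}. Holowinsky and Soundararajan \cite{HS} proved the corresponding statement for holomorphic eigenforms of large weight.

Kowalski, Michel and VanderKam \cite[Conjecture 1.5]{KMV} proposed a version in which the level grows: the mass of a newform on $\Gamma_0(q)\bs\HH$, pushed forward to $\SL_2(\Z)\bs\HH$, should equidistribute as $q\to\infty$. Nelson \cite{Ne} proved this for squarefree $q$, and Nelson, Pitale and Saha \cite{NPS} proved it for all $q$. Their proofs use the triple product formula and the multiplicativity of Fourier coefficients. Neither tool is available in half-integral weight, which is the subject of this paper.

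Let $k\ge1$ be an integer and put $\kappa=k+\frac12$. Let $g\ne0$ be a holomorphic cusp form of weight $\kappa$ on some congruence subgroup, orthogonal to the unary theta series. We call $g$ a \emph{Hecke eigenform} if its adelization lies in the Waldspurger packet of a single cuspidal representation $\pi$ of $\mathrm{PGL}_2(\A)$; see Section \ref{s:packets}. The \emph{conductor} $q$ of $g$ is the conductor of $\pi$. This definition covers the eigenforms of almost all $T_{p^2}$ in any space $S_\kappa(\Gamma_0(4N),\chi)$, for which $\pi$ is a twist of the Shimura lift. For a Kohnen newform of level $4N$, with $N$ odd and squarefree, one has $q\asymp N$.

Fix a congruence subgroup $\Gamma\subset\SL_2(\Z)$. Choose $\Gamma'\subset\Gamma$ of finite index that leaves $y^\kappa|g|^2$ invariant, and set
\[
\rho_g(z):=c_g\sum_{\gamma\in\Gamma'\bs\Gamma}\im(\gamma z)^\kappa|g(\gamma z)|^2 .
\]
Here $c_g>0$ is chosen so that $\rho_g$ has mean value $1$ on $\Gamma\bs\HH$ for the measure $d\mu=y^{-2}dx\,dy$. Thus $\rho_g$ is the density of the pushforward of the mass of $g$. The half-integral weight analogue of the conjecture in \cite{KMV}, stated in the hybrid form of \cite{NPS}, is as follows.

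\begin{conj}\label{conj}
Let $g$ run through Hecke eigenforms with $kq\to\infty$. Then $\int_{\Gamma\bs\HH}\Phi\rho_g\,d\mu\to\int_{\Gamma\bs\HH}\Phi\,d\mu$ for every bounded continuous function $\Phi$ on $\Gamma\bs\HH$.
\end{conj}

Lester and Radziwi{\l}{\l} \cite{LR} proved this under GRH for forms in the Kohnen plus space of level $4$, as $k\to\infty$. To our knowledge the level aspect has been open even under GRH, and even for Kohnen newforms of level $4N$ with $N$ prime.

\subsection{Results}
We prove Conjecture \ref{conj} under GRH, with no restriction on the level or the character.

\begin{thm}\label{t:main}
Assume GRH. Let $g$ be a Hecke eigenform of weight $k+\frac12$ and conductor $q$. For every $\Phi\in C_c^\infty(\Gamma\bs\HH)$ and $\eps>0$,
\[
\int_{\Gamma\bs\HH}\Phi\rho_g\,d\mu=\int_{\Gamma\bs\HH}\Phi\,d\mu+O_{\Gamma,\Phi,\eps}\big((\log 2kq)^{-1/4+\eps}\big).
\]
In particular, Conjecture \ref{conj} holds.
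\end{thm}

The last assertion follows from the first because $\rho_g\,d\mu$ and $d\mu$ have the same total mass. When the weight is fixed, no test function is needed. Put $\hgt(z):=\max_{\gamma\in\SL_2(\Z)}\im(\gamma z)$.

\begin{thm}\label{t:point}
Assume GRH. For $g$ as above and all $z\in\HH$,
\[
\rho_g(z)=1+O_{\Gamma,k,\eps}\big(\hgt(z)(\log 2q)^{-1/4+\eps}\big).
\]
\end{thm}

Theorem \ref{t:point} has a consequence for central $L$-values. Let $f$ be a newform of weight $2k$ on $\Gamma_0(P)$, where $P$ is an odd prime, with root number $-1$ and normalized Hecke eigenvalues $\lambda_f(n)$. Let $\mathcal D$ be the set of $D>0$ coprime to $P$ for which $-D$ is a square modulo $4P$. For $D\in\mathcal D$ write $-D=D_0v^2$ with $D_0$ a fundamental discriminant, and define
\[
L^*(D):=L(\tfrac12,f\otimes\chi_{D_0})\prod_{p^t\| v}\big(\lambda_f(p^t)-\chi_{D_0}(p)p^{-1/2}\lambda_f(p^{t-1})\big)^2 .
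\]
For fixed $f$, Rankin--Selberg theory shows that $c_f:=\lim_{X\to\infty}X^{-1}\sum_{D\in\mathcal D,\,D\le X}L^*(D)$ exists. We show that this mean value is already attained for $X=o(P)$.

\begin{cor}\label{c:moment}
Assume GRH, and fix $k$ and $\eps>0$. As $P\to\infty$ we have
\[
\sum_{\substack{D\in\mathcal D\\ X<D\le 2X}}L^*(D)\sim c_fX,
\]
uniformly in $f$ and in $P(\log P)^{-1/4+\eps}\le X\le P/3$.
\end{cor}

Hoffstein and Kontorovich \cite{HK} explain that the length $X=P$ corresponds to the convexity bound for the associated double Dirichlet series. That series has no Euler product, so GRH does not apply to it directly. Corollary \ref{c:moment} passes this barrier by a power of the logarithm.

All three results are conditional. We use GRH for the quadratic twists of $L(s,\pi)$ and for $L(s,\ad\,\pi)$.

\subsection{Overview of the proof}
The Fourier coefficients of $\rho_g$ are shifted convolution sums that involve the expansions of $g$ at all of its cusps. We do not compute these expansions. Waldspurger's formula shows that the $\xi$-th coefficient, in mean square over the cusps, is essentially
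\[
J(\xi)\,L(\tfrac12,\pi\otimes\chi_\xi),
\]
where $J$ is a probability density on the product of the $\Q_p$ at the ramified primes.

We need only two properties of $J$. It is constant on the orbits of the squares of units. It also gives nearly all of its mass to those $\xi$ whose denominator is almost as large as the level. The second property comes from the representation theory of $\SL_2(\Z_p)$ and holds for every vector, so no newform theory is required.

Each of the relevant orbits then contains enough rational numbers $\xi$ for Soundararajan's method \cite{So1} to apply. It shows that
\[
\sqrt{L(\tfrac12,\pi\otimes\chi_\xi)\,L(\tfrac12,\pi\otimes\chi_{\xi+\ell})}
\]
is logarithmically small on average when $\ell\neq0$. Hence $\rho_g$ is nearly invariant under horizontal translations. These translations and their conjugates under $\SL_2(\Z)$ generate $\SL_2(\R)$, so $\rho_g$ is nearly constant. An upper bound for the mass in the cusps identifies the constant.

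\subsection{Comparison with other work}
Estimating shifted convolution sums in absolute value is an idea of Holowinsky \cite{Ho}. Its combination with Waldspurger's formula and Soundararajan's method is due to Lester and Radziwi{\l}{\l} \cite{LR}. The large deviation argument in Section \ref{s:large} follows \cite{So1}, in the arrangement of \cite{LR} and \cite[Section 4]{JLS}. The main new ingredient here is the uniform treatment of ramification in Section \ref{s:whit}.

The constant term is also handled differently. In \cite{LR} it is evaluated with an auxiliary Eisenstein series and a first moment asymptotic, and the resulting rate is an unspecified power of $\log k$. Our invariance argument is a variant of Holowinsky's device of passing to low horocycles. It needs only upper bounds and loses nothing in the exponent $1/4$. For newforms of integral weight, locally uniform convergence in the level aspect was recently obtained in \cite{BQ}.

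\subsection{Plan for the paper}
Section \ref{s:whit} treats the Whittaker coefficients of $g$. Section \ref{s:red} deduces Theorems \ref{t:main} and \ref{t:point} from Proposition \ref{p:shift}, which is proved in Section \ref{s:proof}. Section \ref{s:moment} proves Corollary \ref{c:moment}.

\subsection{Notation}
If the theorems hold for $\Gamma$, then they hold for any larger congruence subgroup. We may therefore take $\Gamma=\Gamma(M)$ with $4\mid M$. Implied constants may depend on $M$ and $\eps$, and $\eps>0$ may change from line to line.

We write $e(x)=e^{2\pi ix}$ and $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. The functions $d(n)$ and $\omega(n)$ count the divisors and the prime divisors of $n$. Let $\psi$ be the standard character of $\A/\Q$, with $\psi_\infty(x)=e(x)$. For $\xi\in\Q^\times$ put $\psi_\xi(x)=\psi(\xi x)$, and let $\chi_\xi$ be the character attached to $\Q(\sqrt\xi)$. We denote by $L^S$ the finite part of an $L$-function with the Euler factors in $S$ removed. Compact groups and $\SL_2(\Q)\bs\SL_2(\A)$ carry their invariant probability measures.

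\section{Whittaker coefficients}\label{s:whit}

\subsection{Waldspurger packets}\label{s:packets}
We recall some results of Waldspurger \cite{Wa1,Wa2}. Consider the genuine cusp forms on the metaplectic cover of $\SL_2(\A)$ that are orthogonal to the unary theta series. They form a multiplicity free sum of irreducible representations $\sigma$. The near equivalence classes of these $\sigma$ are called packets, and each is attached to a cuspidal representation $\pi$ of $\mathrm{PGL}_2(\A)$. For each $\xi\in\Q^\times$, at most one member of the packet has a nonzero $\psi_\xi$-Whittaker coefficient, and the $\psi_\xi$-theta lift of that member is $\pi\otimes\chi_\xi$.

Let $\varphi$ be the adelization of $g$, scaled so that $\|\varphi\|=1$. By hypothesis $\varphi$ lies in the sum of the members of one packet. The representation $\pi$ comes from a newform of weight $2k$, with normalized Hecke eigenvalues $\lambda(n)$. By Deligne's theorem every $\pi_p$ is tempered, and hence so is every $\sigma_p$.

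Let $K$ and $K_p$ be the inverse images of $\SL_2(\widehat\Z)$ and $\SL_2(\Z_p)$ in the cover. For $4\mid N$, the theta multiplier lifts the principal congruence subgroup of level $N$ to a normal subgroup $K(N)$ of $K$. We write $K_p(p^j)$ for its local components. Let $g_z=n(x)\,\mathrm{diag}(y^{1/2},y^{-1/2})$ at the real place. Strong approximation gives
\begin{equation}\label{e:rho}
\rho(z):=\rho_g(z)=\int_{K(M)}|\varphi(g_zh)|^2\,dh .
\end{equation}
For $\gamma\in\SL_2(\Z)$, the function $\rho(\gamma z)$ is the same average over a coset of $K(M)$ in $K$.

\subsection{Reduction to a single level}
Define the level of an irreducible genuine representation of $K$ to be the least multiple $N$ of $M$ such that $K(N)$ acts trivially. Write $\varphi=\sum_N\varphi_N$ by collecting the $K$-types of each level. If $N'\nmid N$, then $\varphi_N$ is $K(N)$-invariant, whereas $\varphi_{N'}$ has average zero over $K(N)$. So the cross terms in \eqref{e:rho} vanish, and $\rho$ is a convex combination of the densities attached to the nonzero $\varphi_N$.

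Suppose $\varphi_N\neq0$. Then $\pi$ is unramified outside $N$, and
\begin{equation}\label{e:cond}
q\le N^{O(1)}.
\end{equation}
Indeed, after the substitution $z\mapsto Nz$ the classical form attached to $\varphi_N$ is a sum of eigenforms on $\Gamma_0(N^2)$ with various characters. Their Shimura lifts have level dividing $N^2$ by \cite{Ni,Ci}, and these lifts are twists of $\pi$ by characters modulo $N^2$.

We may therefore assume from now on that $\varphi=\varphi_N$. Put
\[
Q:=kN,\qquad S:=\{p:\ p\mid N\}.
\]
By \eqref{e:cond} we have $\log Q\gg\log 2kq$. It suffices to prove both theorems with $\log Q$ in the error terms.

\subsection{Waldspurger's formula}
Let $\Q_S=\prod_{p\in S}\Q_p$ and $\Z_S=\prod_{p\in S}\Z_p$. We identify $\Q_S$ with its dual by means of $\psi$. Each unit vector $h\varphi$ with $h\in K$ has a spectral measure for the action of $n(\Q_S)$. Let $\nu$ be the average of these probability measures over $h\in K$.

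On $\Q_S^\times$ the measure $\nu$ has a locally constant density $J$; see \cite{Qiu}. Since $K$ contains the diagonal matrices, $J$ is invariant under $(\Z_S^\times)^2$. Since $K(N)$ fixes every $h\varphi$, the measure $\nu$ is supported on $N^{-1}\Z_S$.

For a positive $\xi\in N^{-1}\Z$ define
\[
\Lambda(\xi):=|L^S(\tfrac12,\pi\otimes\chi_\xi)|\prod_{p\notin S}\beta_p(\xi)^2,\qquad
\beta_p(\xi):=\lambda(p^t)-\frac{\chi_\xi(p)}{\sqrt p}\lambda(p^{t-1}),
\]
where $t=\lfloor v_p(\xi)/2\rfloor$ and $\lambda(p^{-1})=0$. For all other $\xi\in\Q$ put $\Lambda(\xi)=0$. Finally, let
\[
W_\xi(h):=\int_{\Q\bs\A}\varphi(n(x)h)\psi(-\xi x)\,dx,\qquad w(t):=\frac{t^{\kappa-1}e^{-t}}{\Gamma(\kappa)} .
\]
Because $g$ is holomorphic and cuspidal, $W_\xi(g_zh)=0$ for $h\in K$ and $\xi\le0$.

\begin{lem}\label{l:wald}
For $\xi>0$ and $y>0$ we have
\[
\int_K|W_\xi(g_{iy}h)|^2\,dh\ll\frac{J(\xi)\Lambda(\xi)}{L^S(1,\ad\,\pi)}\,y\,w(4\pi\xi y).
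\]
\end{lem}

\begin{proof}
We use Waldspurger's formula in the form proved by Baruch and Mao \cite{BM} and by Qiu \cite{Qiu}. Suppose that $\sigma$ has a nonzero $\psi_\xi$-Whittaker functional $\ell_\xi$. Then for $\phi=\otimes\phi_v\in\sigma$,
\[
|\ell_\xi(\phi)|^2=\frac{\zeta^T(2)L^T(\frac12,\pi\otimes\chi_\xi)}{2L^T(1,\ad\,\pi)}\prod_{v\in T}I_v(\xi).
\]
Here $T$ is any sufficiently large finite set of places, and $I_v$ is the Fourier transform of $x\mapsto\langle n(x)\phi_v,\phi_v\rangle$, taken in the sense of distributions. In other words, $I_v$ is the density on $\Q_v^\times$ of the spectral measure of $\phi_v$. The formula holds as an identity of Hermitian forms. It therefore extends to vectors that do not factor over $S$, with the joint spectral density in place of $\prod_{p\in S}I_p$.

At infinity, the translate by $g_{iy}$ of the unit lowest weight vector has matrix coefficient $(1-ix/2y)^{-\kappa}$. Hence $I_\infty(\xi)=4\pi y\,w(4\pi\xi y)$. For $p\notin S$ the vector is spherical, and $I_p$ vanishes outside $\Z_p$. On $\Z_p$ the unramified computation \cite{BM} and the Hecke relations \cite{Sh} give
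\[
I_p(\xi)=\frac{\zeta_p(2)L_p(\frac12,\pi\otimes\chi_\xi)}{L_p(1,\ad\,\pi)}\beta_p(\xi)^2 .
\]
Only one component $\sigma$ of $\varphi$ contributes to $W_\xi$, and its spectral density is at most that of the whole vector. We apply the formula to that component of $g_{iy}h\varphi$ and average over $h\in K$.
\end{proof}

\subsection{Denominators}
For $\xi\in\Q_S^\times\cap N^{-1}\Z_S$ define the positive integer
\[
u(\xi):=\prod_{p\in S}p^{v_p(N\xi)} .
\]
It measures how far the denominator of $\xi$ falls short of $N$. The next lemma says that it is usually small.

\begin{lem}\label{l:denom}
We have $\nu\{\xi:\ u(\xi)>Q^{1/10}\}\ll Q^{-1/2000}$.
\end{lem}

\begin{proof}
Let $p^j\|N$ with $j\geq1$, and let $s\ge1$. Let $\Pi_s$ be the orthogonal projection of $\sigma_p$ onto the vectors fixed by $n(p^{j-s}\Z_p)$. This is the spectral projection for the condition $v_p(N\xi)\ge s$. Put $A_s=\int_{K_p}h^{-1}\Pi_sh\,dh$.

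Let $V_p\subset\sigma_p$ be the sum of the $K_p$-types that can occur in $\varphi$. These are trivial on $K_p(p^j)$, and they are nontrivial on $K_p(p^{j-1})$ unless $j=v_p(M)$. The operators $A_s$ are positive, decrease with $s$, and preserve $V_p$. We claim that
\begin{equation}\label{e:local}
\|A_s|_{V_p}\|\ll p^{-s/60}.
\end{equation}

Suppose first that $s\le10j$. If $j=v_p(M)$, or if $p=2$ and $j\le3$, then $p^s$ is bounded and there is nothing to prove. In the remaining cases it suffices to obtain the bound $O(p^{-s/6})$ for $s\le j$, by monotonicity. For such $s$, Schur's lemma shows that $A_s$ acts on a $K_p$-type $\tau$ by the scalar
\[
\dim\tau^{n(p^{j-s}\Z_p)}/\dim\tau .
\]
If $j=1$, then $\tau$ is a nontrivial irreducible representation of $\SL_2(\mathbb F_p)$. The numerator is at most $2$ and the denominator is at least $(p-1)/2$, which is enough.

Now let $j\ge2$ and $s\le j/2$. Then $K_p(p^{j-s})/K_p(p^j)\simeq\mathfrak{sl}_2(\Z/p^s\Z)$. By Clifford theory, this group acts on $\tau$ through a single $K_p$-orbit of characters $Z\mapsto e(\theta(Z)/p^s)$, all with the same multiplicity. The linear form $\theta$ is nonzero modulo $p$, because $\tau$ is nontrivial on $K_p(p^{j-1})$. The scalar above is therefore the proportion of $(a:c)\in\mathbb P^1(\Z/p^s\Z)$ for which
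\[
\theta\begin{pmatrix}-ac&a^2\\-c^2&ac\end{pmatrix}\equiv0\pmod{p^s}.
\]
The left side is a binary quadratic form that is nonzero modulo $p$. It has $O(p^{s/2})$ zeros in $\mathbb P^1(\Z/p^s\Z)$, so the proportion is $O(p^{-s/2})$. Since $\lfloor j/2\rfloor\ge j/3$, monotonicity gives the bound $O(p^{-s/6})$ for all $s\le j$.

Suppose next that $s>10j$, and let $\phi\in V_p$ be a unit vector. The representation $\sigma_p\otimes\overline{\sigma_p}$ of $\SL_2(\Q_p)$ is tempered. The $\SL_2(\Z_p)$-span of $\phi\otimes\bar\phi$ has dimension at most $p^{3j}$. By \cite[Theorem 2]{CHH}, the matrix coefficient of $\phi\otimes\bar\phi$ is at most this dimension times the Harish-Chandra function $\Xi$. Thus
\[
|\langle n(x)\phi,\phi\rangle|^2\le p^{3j}\,\Xi(n(x))\ll p^{3j}(1+|x|_p)^{-2/3}.
\]
Averaging $\langle n(x)\phi,\phi\rangle$ over $x\in p^{j-s}\Z_p$ gives $\|\Pi_s\phi\|^2\ll p^{3j/2-(s-j)/3}\le p^{-s/7}$. This completes the proof of \eqref{e:local}.

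The norm of a tensor product of operators is the product of their norms. Hence, for some constant $C$ and all integers $s_p\ge0$,
\[
\nu\{\xi:\ v_p(N\xi)\ge s_p\text{ for all }p\in S\}\le\prod_{p\in S}Cp^{-s_p/60}.
\]
It follows that $\int_{\Q_S^\times}u^{1/120}\,d\nu\le e^{O(\omega(N))}\ll N^\eps$. Markov's inequality finishes the proof.
\end{proof}

\section{Reduction to shifted convolution sums}\label{s:red}

\subsection{The main estimate}
For $\ell\in\Z$ and $X>0$ define
\[
\cS_\ell(X):=\frac1X\sum_{\xi>0}J(\xi)\sqrt{\Lambda(\xi)\Lambda(\xi+\ell/M)}\;e^{-\xi/X}.
\]
We abbreviate $\eta:=(\log Q)^{-1/4+\eps}$.

\begin{prop}\label{p:shift}
Assume GRH.
\begin{enumerate}
\item[(i)] For $0<X\le Q^2$ and all $\ell$, we have $\cS_\ell(X)\ll(Q(1+|\ell|))^\eps$.
\item[(ii)] For $kQ^{-1/20}\le X\le kQ^{1/40}$, we have $\cS_0(X)\ll(\log Q)^\eps$, and $\cS_\ell(X)\ll|\ell|^\eps\eta$ for $\ell\ne0$.
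\end{enumerate}
\end{prop}

We prove this in Section \ref{s:proof}, and in the rest of this section we deduce the theorems from it. We will use Littlewood's estimates, which follow from GRH for $L(s,\ad\,\pi)$ and \eqref{e:cond} (compare \cite[Lemma 5.3]{LR}). For large $Q$ and all $x\ge2$ they read
\begin{equation}\label{e:little}
\sum_{p\le x,\ p\notin S}\frac{\lambda(p^2)}p\ll\log\log\log Q,\qquad L^S(1,\ad\,\pi)^{-1}\ll(\log Q)^\eps .
\end{equation}
Omitting the primes in $S$ is harmless here, since $\sum_{p\mid N}1/p\ll\log\log\log Q$.

\subsection{Fourier coefficients of the density}
For $\gamma\in\SL_2(\Z)$ write
\[
\rho(\gamma(x+iy))=\sum_{\ell\in\Z}\rho_{\gamma,\ell}(y)\,e(\ell x/M).
\]

\begin{lem}\label{l:fourier}
For $Y>0$ we have, uniformly in $k$,
\begin{equation}\label{e:avg}
\int_Y^{2Y}|\rho_{\gamma,\ell}(y)|\frac{dy}y\ll(\log Q)^\eps\big(\cS_\ell(k/Y)+\cS_{-\ell}(k/Y)\big).
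\end{equation}
For $y>0$ we also have
\begin{equation}\label{e:pt}
\rho_{\gamma,\ell}(y)\ll_k(\log Q)^\eps e^{-|\ell|y/M}\big(\cS_\ell(1/y)+\cS_{-\ell}(1/y)\big).
\end{equation}
\end{lem}

\begin{proof}
Insert the expansion $\varphi(g_zh)=\sum_\xi W_\xi(g_{iy}h)e(\xi x)$ into \eqref{e:rho}, taken over the appropriate coset of $K(M)$. Apply the Cauchy--Schwarz inequality in $h$ and enlarge the coset to $K$. With $\xi'=\xi+\ell/M$, Lemma \ref{l:wald} and \eqref{e:little} give
\[
\rho_{\gamma,\ell}(y)\ll(\log Q)^\eps\,y\sum_{\xi,\xi'>0}\sqrt{\Lambda(\xi)\Lambda(\xi')}\,\sqrt{J(\xi)w(4\pi\xi y)\,J(\xi')w(4\pi\xi'y)} .
\]
To prove \eqref{e:avg}, bound the last square root by $J(\xi)w(4\pi\xi y)+J(\xi')w(4\pi\xi'y)$. With $T=4\pi\xi Y$ we have
\[
\int_Y^{2Y}w(4\pi\xi y)\,dy\le\frac1{4\pi\xi}\int_0^\infty w(t)\,\frac{2T}t\,e^{(t-T)/(4\pi k)}\,dt\ll\frac Yk e^{-\xi Y/k},
\]
and \eqref{e:avg} follows. To prove \eqref{e:pt}, use $\sqrt{J(\xi)J(\xi')}\le J(\xi)+J(\xi')$ and $w(t)\ll_ke^{-t/2}$. Then note that $\pi(\xi+\xi')\ge\max(\xi,\xi')+|\ell|/M$.
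\end{proof}

Sum \eqref{e:avg} with $\ell=0$ over dyadic $Y$. We use Proposition \ref{p:shift}(ii) for $Y\le Q^{1/20}$ and Proposition \ref{p:shift}(i) for larger $Y$. For each fixed $c>0$ this gives
\begin{equation}\label{e:tail}
\int_{c\log Q}^\infty\rho_{\gamma,0}(y)\frac{dy}{y^2}\ll_c(\log Q)^{-1+\eps}.
\end{equation}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:point}}
If $Q$ is bounded, then Theorem \ref{t:main} is trivial, and Theorem \ref{t:point} follows from \eqref{e:pt} and Proposition \ref{p:shift}(i). So let $Q$ be large. We treat two cases together.
\begin{enumerate}
\item[(a)] $\Psi$ is a fixed function in $C_c^\infty(\HH)$, and $k$ is arbitrary.
\item[(b)] $\Psi\,d\mu$ is the unit point mass at $i$, and $k$ is fixed.
\end{enumerate}
Implied constants may depend on $\Psi$ in case (a) and on $k$ in case (b). For $h\in\SL_2(\R)$, $\gamma\in\SL_2(\Z)$ and a nonzero row vector $\bv=(c,d)\in\R^2$, put
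\[
U(h):=\int_\HH\Psi(z)\rho(hz)\,d\mu,\qquad F_\gamma(\bv):=\int_\HH\Psi(z)\,\rho_{\gamma,0}\Big(\frac y{|cz+d|^2}\Big)\,d\mu .
\]

\emph{Step 1: removing the nonzero frequencies.} Suppose that $h$ has bottom row $\bv$, and put $Y=\im(hi)=|\bv|^{-2}$. We claim that
\begin{equation}\label{e:UF}
U(\gamma h)=F_\gamma(\bv)+O\big(\eta(1+|\bv|^2)\big)\qquad\text{if }(\log Q)^{-1}\le Y\le\log Q .
\end{equation}
In case (a), the difference $U(\gamma h)-F_\gamma(\bv)$ equals
\[
\sum_{\ell\ne0}\int_0^\infty\rho_{\gamma,\ell}(y)\int_\R\Psi(h^{-1}(x+iy))\,e(\ell x/M)\,dx\,\frac{dy}{y^2}.
\]
The function $\Psi\circ h^{-1}$ is supported within bounded hyperbolic distance of $hi$, and its $j$-th derivative in $x$ is $O_j(Y^{-j})$. So the inner integral is supported on $y\asymp Y$ and is $\ll Y(1+|\ell|Y)^{-2}$. By \eqref{e:avg} and Proposition \ref{p:shift}(ii), the difference is
\[
\ll\eta\sum_{\ell\ne0}|\ell|^\eps(1+|\ell|Y)^{-2}\ll\eta(1+Y^{-1})^{1+\eps}.
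\]
In case (b) the same bound follows from \eqref{e:pt}. This proves \eqref{e:UF}.

\emph{Step 2: the functions $F_\gamma$ are nearly constant.} Let $\iota=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. If $h$ has top row $\bv'$ and bottom row $\bv$, then $\iota h$ has bottom row $\bv'$. Applying \eqref{e:UF} to $U(\gamma\iota h)$ in two ways gives
\begin{equation}\label{e:swap}
F_{\gamma\iota}(\bv)=F_\gamma(\bv')+O\big(\eta(|\bv|^2+|\bv'|^2)\big)\qquad\text{if }\det(\bv',\bv)=1,
\end{equation}
provided that $|\bv|^2$ and $|\bv'|^2$ lie between $(\log Q)^{-1}$ and $\log Q$.

If two unit vectors $\bv_1,\bv_2$ make an angle at most $\pi/2$, then there is $\bv$ with $1\le|\bv|\le\sqrt2$ and $\det(\bv_1,\bv)=\det(\bv_2,\bv)=1$. So \eqref{e:swap} shows that $F_\gamma=c_\gamma+O(\eta)$ on the unit circle, where $c_\gamma=F_\gamma(0,1)$. Taking an orthonormal pair in \eqref{e:swap} gives $c_{\gamma\iota}=c_\gamma+O(\eta)$. Also $c_{\gamma n(1)}=c_\gamma$, and $c_\gamma$ depends only on the image of $\gamma$ in $\SL_2(\Z/M\Z)$. This fixed finite group is generated by $\iota$ and $n(1)$. Hence there is a number $c_0$ with $c_\gamma=c_0+O(\eta)$ for all $\gamma$.

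If $|\bv|\ge1$, we may choose a unit vector $\bv'$ in \eqref{e:swap}. This gives $F_\gamma(\bv)=c_0+O(\eta|\bv|^2)$ for all $\gamma$. If $|\bv|\le1$, we may choose $\bv'$ with $|\bv'|=|\bv|^{-1}$, and the previous case gives $F_\gamma(\bv)=c_0+O(\eta|\bv|^{-2})$. Let $\mathcal F$ be the standard fundamental domain of $\SL_2(\Z)$. By \eqref{e:UF} we conclude that
\begin{equation}\label{e:const}
U(\gamma h)=c_0+O(\eta Y)\qquad\text{if }hi\in\mathcal F\text{ and }Y=\im(hi)\le\log Q .
\end{equation}

\emph{Step 3: the value of the constant.} Since $\rho$ has mean value $1$, the mean value of $U$ on $\Gamma(M)\bs\SL_2(\R)$ is $\int\Psi\,d\mu$. Every point of this quotient has the form $\gamma h$ with $hi\in\mathcal F$. By \eqref{e:const}, the points with $Y\le\log Q$ contribute
\[
c_0\big(1+O(1/\log Q)\big)+O(\eta\log\log Q)
\]
to the mean value. At the remaining points, $\hgt(\gamma hz)\gg\log Q$ for all $z$ in the support of $\Psi$. By Fubini's theorem and \eqref{e:tail}, they contribute $O((\log Q)^{-1+\eps})$. Therefore
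\[
c_0=\int_\HH\Psi\,d\mu+O(\eta).
\]

Every $\Phi\in C_c^\infty(\Gamma(M)\bs\HH)$ can be written as $\sum_{\gamma\in\Gamma(M)}\Psi\circ\gamma$ with $\Psi\in C_c^\infty(\HH)$. By unfolding, Theorem \ref{t:main} is then case (a) of \eqref{e:const} with $\gamma=h=1$.

In case (b), \eqref{e:const} is Theorem \ref{t:point} for $\hgt(z)\le\log Q$. For larger heights we use \eqref{e:pt} and Proposition \ref{p:shift} directly. They give $\rho(z)\ll(\log Q)^\eps$ if $\log Q<\hgt(z)\le Q^{1/40}$, and $\rho(z)\ll Q^\eps$ if $\hgt(z)>Q^{1/40}$. In both ranges $|\rho(z)-1|\ll\eta\hgt(z)$, as required. \qed

\section{Proof of Proposition \ref{p:shift}}\label{s:proof}

\subsection{Decomposition into orbits}
Let $\Omega$ be an orbit of $(\Z_S^\times)^2$ in $\Q_S^\times$ with $\nu(\Omega)>0$. The integer $u=u(\xi)$ is constant on $\Omega$. The positive elements of $\Omega\cap N^{-1}\Z$ are the numbers $\xi=un/N$, where $n$ runs over the positive integers in a fixed coset $\Omega_0$ of $(\Z_S^\times)^2$ in $\Z_S^\times$. The volume of $\Omega_0$ is
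\[
\delta:=2^{-\omega(N)-1}\prod_{p\mid N}(1-1/p)\gg N^{-\eps}.
\]
The volume of $\Omega$ is $\delta N/u$, so that
\begin{equation}\label{e:J}
J(\xi)=\frac{\nu(\Omega)\,u}{\delta N}\qquad(\xi\in\Omega).
\end{equation}

GRH implies the Lindel\"of bound $\Lambda(\xi)\ll(Q(1+\xi))^\eps$. Moreover
\[
\frac u{NX}\sum_{n\ge1}e^{-un/(2NX)}\le2 .
\]
Thus for $0<X\le Q^2$ the orbit $\Omega$ contributes
\begin{equation}\label{e:trivial}
\ll\nu(\Omega)\,(Q(1+|\ell|))^\eps
\end{equation}
to $\cS_\ell(X)$. Summing over $\Omega$ proves part (i).

For part (ii) we may assume that $Q$ is large in terms of $\eps$ and that $|\ell|\le Q^{1/20}$, since otherwise (ii) follows from (i). By \eqref{e:trivial} and Lemma \ref{l:denom}, the orbits with $u>Q^{1/10}$ contribute $O(Q^{-1/3000})$ in total. The terms with $\xi>kQ^{1/20}$ are negligible because of the factor $e^{-\xi/X}$.

Now fix an orbit $\Omega$ with $u\le Q^{1/10}$, and an interval $I\subset(0,2kQ^{1/20}]$ of length $kQ^{-1/20}$. The condition $un/N\in I$ confines $n$ to an interval of length
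\[
H:=N|I|/u\ge Q^{17/20}.
\]
Choose $n$ uniformly at random among the integers of this interval that lie in $\Omega_0$, and put
\[
m_1:=un,\qquad m_2:=un+\ell N/M .
\]
These are integers of absolute value at most $3Q^{21/20}$.

\begin{lem}\label{l:equi}
The number of admissible $n$ is $\sim\delta H$. If $(r,N)=1$, then $\PP(m_1\equiv a\bmod r)=1/r+O(Q^{-1/3})$ for every $a$.
\end{lem}

\begin{proof}
The indicator function of $\Omega_0$ is the average of $\chi(\Omega_0)\chi(n)$ over the $2^{\omega(N)+1}$ real characters $\chi$ modulo $2N$. Apply the P\'olya--Vinogradov inequality to the nonprincipal characters. It shows that each class modulo $r$ contains $\delta H/r+O(\sqrt N\log N)$ admissible $n$. Both claims follow, since $\sqrt N\log N/(\delta H)\ll Q^{-7/20+\eps}$ and $(u,r)=1$.
\end{proof}

\begin{prop}\label{p:mom}
Assume GRH. Then $\E\,\Lambda(m_1/N)\ll(\log Q)^\eps$. If $0<|\ell|\le Q^{1/20}$, then
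\[
\E\sqrt{\Lambda(m_1/N)\Lambda(m_2/N)}\ll|\ell|^\eps(\log Q)^{-1/4+\eps}.
\]
\end{prop}

Let us see that this implies part (ii). By \eqref{e:J} and Lemma \ref{l:equi}, the sum of $J(\xi)$ over $\xi\in\Omega\cap I\cap N^{-1}\Z$ is $\ll\nu(\Omega)|I|$. Cover $(0,kQ^{1/20}]$ by consecutive intervals $I$ as above. Since $|I|\le X$, we have
\[
\frac1X\sum_I|I|\,e^{-(\inf I)/X}\ll1 .
\]
So $\Omega$ contributes to $\cS_\ell(X)$ at most $O(\nu(\Omega))$ times the bound of Proposition \ref{p:mom}, and we sum over $\Omega$. It remains to prove Proposition \ref{p:mom}.

\subsection{Preliminary estimates}
Write $\mathcal L=\log\log Q$. For $m>0$ let $\mathfrak f(m)$ be the largest integer coprime to $N$ whose square divides $m$. For $m\le0$ put $\mathfrak f(m)=1$.

\begin{lem}\label{l:square}
For fixed $A>0$ and $i=1,2$, we have $\E\,d(\mathfrak f(m_i))^A\ll_A1$.
\end{lem}

\begin{proof}
By Lemma \ref{l:equi}, the values $\mathfrak f(m_i)\le Q^{1/10}$ contribute
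\[
\ll\sum_{v\le Q^{1/10}}d(v)^A\big(v^{-2}+Q^{-1/3}\big)\ll1 .
\]
The number of $n$ with $\mathfrak f(m_i)>Q^{1/10}$ is
\[
\ll\sum_{Q^{1/10}<v\le Q^{1/2}}\Big(\frac H{v^2}+1\Big)+\sum_{v>Q^{1/2}}\frac{Q^{21/20}}{v^2}\ll HQ^{-1/10}.
\]
These $n$ contribute $O(Q^{-1/10+\eps})$, by the divisor bound.
\end{proof}

For $x\ge10$ and $t\geq1$ put $\vartheta_x(t):=t^{-1/\log x}\max(0,1-\log t/\log x)$. Then $0\le\vartheta_x\le1$ and $1-\vartheta_x(t)\le2\log t/\log x$.

\begin{lem}\label{l:log}
Assume GRH. For $10\le x\le Q$ and $0<m\le Q^2$,
\[
\log\Lambda(m/N)\le\sum_{p\le x,\ p\notin S}\frac{\lambda(p)\vartheta_x(p)}{\sqrt p}\Big(\frac{Nm}p\Big)-\frac{\mathcal L}2+O\Big(\frac{\log Q}{\log x}+\log\mathcal L+\log d(\mathfrak f(m))\Big).
\]
\end{lem}

\begin{proof}
Put $\xi=m/N$. By \eqref{e:cond}, the analytic conductor of $\pi\otimes\chi_\xi$ is $Q^{O(1)}$. Let $\alpha_p,\alpha_p'$ be its local parameters, which have absolute value at most $1$. Chandee's inequality \cite[Theorem 2.1]{Ch} gives
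\[
\log|L(\tfrac12,\pi\otimes\chi_\xi)|\le\sum_{p^j\le x}\frac{\alpha_p^j+\alpha_p'^{\,j}}{j\,p^{j/2}}\,\vartheta_x(p^j)+O\Big(\frac{\log Q}{\log x}\Big).
\]
The terms with $j\ge3$ contribute $O(1)$. To pass to $L^S$ we subtract $\log L_p(\frac12,\pi\otimes\chi_\xi)$ for each $p\in S$. What remains of these primes is
\[
\ll\sum_{p\mid N}\Big(\frac{1-\vartheta_x(p)}{\sqrt p}+\frac1p\Big)\ll\frac{\log Q}{\log x}+\log\mathcal L .
\]

For $p\notin S$ we have $\alpha_p^2+\alpha_p'^{\,2}=(\lambda(p^2)-1)\chi_\xi(p)^2$, and $\chi_\xi(p)^2=1$ unless $p\mid m$. By \eqref{e:little}, the terms with $j=2$ therefore contribute
\[
-\tfrac12\log\log x+O(\log\mathcal L)\le-\frac{\mathcal L}2+\frac{\log Q}{\log x}+O(\log\mathcal L).
\]
In the terms with $j=1$ we have $\chi_\xi(p)=(\frac{Nm}p)$ unless $p\mid\mathfrak f(m)$. Finally, $\prod_{p\notin S}\beta_p(\xi)^2\le d(\mathfrak f(m))^4$ by Deligne's bound.
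\end{proof}

\subsection{Moments of Dirichlet polynomials}
We prove the two bounds of Proposition \ref{p:mom} together, taking $b=1$ for the first and $b=2$ for the second. Call a prime $p$ \emph{good} if $p\nmid N$ when $b=1$, and if $p\nmid N\ell$ when $b=2$. Good primes are odd. For good $p$ put
\[
Z_p:=\sum_{i=1}^b\Big(\frac{m_i}p\Big).
\]

\begin{lem}\label{l:moments}
Let $a_p$ be real numbers supported on the good primes $p\le t$, with $|a_p|\le2/\sqrt p$. Let $B\ge\max(2,\,b\sum a_p^2)$. For every integer $r\ge1$ with $t^r\le Q^{1/20}$,
\[
\E\Big(\sum_pa_pZ_p\Big)^{2r}\ll\Big(\frac{2rB}e\Big)^r .
\]
\end{lem}

\begin{proof}
We may assume $t\ge3$. Expanding the power gives at most $t^{2r}$ terms. Each term is at most $3^{2r}$ in size and depends on $m_1$ to a modulus at most $t^{2r}$. By Lemma \ref{l:equi}, we may therefore replace the residues $m_1\bmod p$ by independent uniform residues, at a cost of $O(t^{6r}Q^{-1/3})=O(1)$.

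We claim that $\E e^{sZ_p}\le(\cosh s)^b$ in this model, for all real $s$. Put $\varsigma=\sinh s$ and $c=\cosh s-1$, so that $e^{sa}=1+\varsigma a+ca^2$ for $a\in\{0,\pm1\}$. The claim is clear for $b=1$. For $b=2$, let $a,a'$ be the two Legendre symbols. They have mean zero and mean square $1-1/p$. Since $m_1\not\equiv m_2\pmod p$, we also have
\[
\E\,aa'=-\frac1p,\qquad\E\,a^2a'^2=1-\frac2p,\qquad|\E\,aa'^2|=|\E\,a^2a'|=\frac1p .
\]
Hence $\E e^{sZ_p}\le(1+c)^2-(|\varsigma|-c)^2/p$, which proves the claim.

It follows that $Z=\sum a_pZ_p$ satisfies $\E e^{sZ}\le e^{s^2B/2}$ in the model. Now use $Z^{2r}\le(2r/es)^{2r}(e^{sZ}+e^{-sZ})$ with $s=\sqrt{2r/B}$.
\end{proof}

\subsection{Proof of Proposition \ref{p:mom}}\label{s:large}
Let $C$ be a large constant. Define $R\in[-\infty,\infty)$ by
\[
e^R:=d_0^{-C}\prod_{i=1}^b\frac{(\log Q)^{1/2}\,\Lambda(m_i/N)}{d(\mathfrak f(m_i))^C},
\]
where $d_0=1$ if $b=1$ and $d_0=d(|\ell|)$ if $b=2$. The factor $d_0^{-C}$ absorbs the primes dividing $\ell$. So Lemma \ref{l:log} gives, for $10\le x\le Q$,
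\begin{equation}\label{e:R}
R\le\sum_{p\le x\text{ good}}a_pZ_p+O\Big(\frac{\log Q}{\log x}+\log\mathcal L\Big),\qquad a_p=\frac{\lambda(p)\vartheta_x(p)}{\sqrt p}\Big(\frac Np\Big).
\end{equation}
Fix a small $\eps>0$. We claim that
\begin{equation}\label{e:dev}
\PP(R\ge V)\ll\exp\Big(-\frac{(1-O(\eps))V^2}{2b\mathcal L}\Big)+e^{-10V}\qquad(V\ge\eps\mathcal L),
\end{equation}
where the constant in $O(\eps)$ does not depend on $\eps$.

Taking $x=10$ in \eqref{e:R} shows that $R\le C_1\log Q$, with $C_1$ independent of $\eps$. We may thus assume $V\le C_1\log Q$. Then $x=Q^{1/(\eps V)}$ lies in $[10,Q]$. Put $z=x^{1/\mathcal L}$, and split the sum in \eqref{e:R} as $\Sigma_1+\Sigma_2$ according as $p\le z$ or $z<p\le x$. If $R\ge V$, then either $\Sigma_1\ge V_1:=(1-C_2\eps)V$ or $\Sigma_2\ge\eps V$, for a suitable constant $C_2$.

For $\Sigma_1$ we may take $B=(1+\eps)b\mathcal L$ in Lemma \ref{l:moments}, by \eqref{e:little} and the identity $\lambda(p)^2=1+\lambda(p^2)$. The lemma allows any $r\le\eps V\mathcal L/20$. We choose $r=\lfloor\min(V_1^2/2B,\,10V)\rfloor$ and obtain
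\[
\PP(\Sigma_1\ge V_1)\ll\Big(\frac{2rB}{eV_1^2}\Big)^r\le e^{-r}\ll e^{-V_1^2/2B}+e^{-10V}.
\]
For $\Sigma_2$ we may take $B\ll\log\mathcal L$, since $\sum_{z<p\le x}1/p\ll\log\mathcal L$. With $r=\lfloor\eps V/20\rfloor$ we obtain
\[
\PP(\Sigma_2\ge\eps V)\ll\Big(\frac{C_3\log\mathcal L}{\eps V}\Big)^r\ll e^{-10V},
\]
because $V\ge\eps\mathcal L$ and $Q$ is large. This proves \eqref{e:dev}.

For $0<t\le2$, integrating \eqref{e:dev} gives
\[
\E e^{tR}\ll e^{t\eps\mathcal L}+\int_{\eps\mathcal L}^\infty e^{tV}\,\PP(R\ge V)\,dV\ll(\log Q)^{bt^2/2+O(\eps)}.
\]
We take $t=(1+\eps)/b$. H\"older's inequality and Lemma \ref{l:square} then yield
\[
\E\prod_{i=1}^b\Lambda(m_i/N)^{1/b}\ll d_0^C(\log Q)^{-1/2}\big(\E e^{tR}\big)^{1/(1+\eps)}\ll d_0^C(\log Q)^{\frac1{2b}-\frac12+O(\eps)}.
\]
The exponent is $O(\eps)$ for $b=1$ and $-\frac14+O(\eps)$ for $b=2$. This proves Proposition \ref{p:mom}, and hence Proposition \ref{p:shift}. \qed

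\section{A first moment of quadratic twists}\label{s:moment}

\begin{proof}[Proof of Corollary \ref{c:moment}]
By \cite{SZ}, the newform $f$ corresponds to a Jacobi cusp form of weight $k+1$ and index $P$. Its theta components are the forms of weight $\kappa$ given by
\[
h_r(z)=\sum_{\substack{D>0\\ D\equiv-r^2\ (4P)}}C(D,r)\,e\Big(\frac{Dz}{4P}\Big),\qquad r\in\Z/2P\Z .
\]
They transform under a unitary Weil representation, so $y^\kappa\sum_r|h_r|^2$ is $\SL_2(\Z)$-invariant \cite[\S5]{EZ}. We scale this function to have mean value $1$, and we let $\|h_r\|^2$ denote the mean value of $y^\kappa|h_r|^2$. Put
\[
A(D):=\Big(\frac D{4P}\Big)^{1-\kappa}\sum_r|C(D,r)|^2 .
\]
The formula of Gross, Kohnen and Zagier \cite[\S II.4]{GKZ} and the Hecke relations show that $A(D)=\alpha L^*(D)$ for all $D\in\mathcal D$, where $\alpha>0$ does not depend on $D$.

Each nonzero $h_r$ is a Hecke eigenform in our sense, and its lift $\pi$ is a quadratic twist of $f$; see \cite[Chapter 7]{BS}. A twist of the Steinberg representation is ramified, so $P\mid q$. With $\Gamma=\SL_2(\Z)$ we have $y^\kappa\sum_r|h_r|^2=\sum_r\|h_r\|^2\rho_{h_r}$. Theorem \ref{t:point} therefore gives
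\[
y^\kappa\sum_r|h_r(z)|^2=1+O\big(\hgt(z)(\log P)^{-1/4+\eps/2}\big).
\]

Take any sequence of pairs $(f,X)$ as in the corollary, with $P\to\infty$. Fix $t>0$ and average the last estimate over the line $y=tP/X$, on which $\hgt(z)\ll_t(\log P)^{1/4-\eps}$. We obtain
\[
\frac PX\sum_{D>0}A(D)\Big(\frac DX\Big)^{\kappa-1}e^{-\pi tD/X}\longrightarrow\frac{4^{\kappa-1}}{t^\kappa}=a\int_0^\infty s^{\kappa-1}e^{-\pi ts}\,ds,\qquad a:=\frac{(4\pi)^\kappa}{4\Gamma(\kappa)} .
\]
The left side is the Laplace transform of a positive measure. By the continuity theorem for Laplace transforms, these measures converge vaguely to $as^{\kappa-1}ds$. Since $2X<P$, we deduce that
\begin{equation}\label{e:short}
\alpha\sum_{\substack{D\in\mathcal D\\X<D\le2X}}L^*(D)=\sum_{X<D\le2X}A(D)\sim\frac{aX}P .
\end{equation}

It remains to identify the constant. For fixed $f$ and $r$, the Rankin--Selberg method gives
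\[
\sum_{D\le X}\Big(\frac D{4P}\Big)^{1-\kappa}|C(D,r)|^2=\big(\|h_r\|^2+o(1)\big)\frac{aX}P\qquad(X\to\infty).
\]
Hence $\alpha c_f=aP^{-1}(1-\|h_0\|^2-\|h_P\|^2)$.

The Weil representation of $\SL_2(\mathbb F_P)$ on $\mathbb C[\mathbb F_P]$ is the sum of two inequivalent irreducible representations, of dimensions $(P\pm1)/2$. By Schur's lemma, the average of the conjugates of the projection onto the coordinate $r\equiv0\pmod P$ has norm at most $2/(P-1)$. It follows that $\|h_0\|^2+\|h_P\|^2\le2/(P-1)$. Thus $\alpha c_f\sim a/P$, and \eqref{e:short} proves the corollary.
\end{proof}

\end{document}
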